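\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\YM}{\mathcal{YM}}
\newcommand{\A}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\newcommand{\dvol}{\operatorname{dvol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Convergence of the Yang--Mills flow]{Convergence of the Yang--Mills Flow over Real Analytic Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
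\subjclass[2020]{58E15, 53C07, 58J35, 35B40}

\begin{document}

\begin{abstract}
We prove that every solution of the Yang--Mills gradient flow over a closed real analytic Riemannian four-manifold has finite $L^2$-length. As time tends to infinity it converges to a Yang--Mills connection away from finitely many points, without passing to a subsequence and without gauge transformations. These points, and the energy lost at each of them, are uniquely determined. There is no restriction on the compact structure group, the bundle, the energy, or the bubbles which form. We furthermore show that on each Morse stratum the limit depends continuously on the initial connection.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $G$ be a compact Lie group and $P$ a principal $G$-bundle over a closed, connected, oriented Riemannian manifold $(X,g)$. Morse theory for the Yang--Mills functional
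\[
\YM\colon\A(P)\to\R,\qquad\YM(A)=\frac12\int_X|F_A|^2\,\dvol
\]
rests on the long-time behaviour of its $L^2$-gradient flow
\begin{equation}\label{eq:flow}
\partial_sA+d_A^{\ast}F_A=0.
\end{equation}
Atiyah and Bott (cf.~\cite{AB}) proposed to decompose the space $\A(P)$ of smooth connections into the stable sets of this flow. This requires every flow line to have a limit, which was shown by Daskalopoulos for surfaces and by R\aa de in dimensions two and three (cf.~\cite{Das,Rade}). The difficulties with \eqref{eq:flow} beyond dimension two led Janner and Swoboda (cf.~\cite{JS}) to study an elliptic substitute for it.

In the critical dimension four, weak solutions were constructed by Struwe and Schlatter (cf.~\cite{Struwe,Schlatter}), and Waldron proved that smooth solutions exist for all time (cf.~\cite{W2}). Curvature may still concentrate as $s\to\infty$. The general theory gives convergence away from finitely many points only along sequences of times and modulo gauge. It leaves open whether the limit connection and the concentration points depend on the sequence. Independence is known if no bubbles form, by the \L ojasiewicz--Simon inequality (cf.~\cite{Simon,Feehan}). It is known under hypotheses on the self-dual curvature which exclude bubbles (cf.~\cite{W1,DaW}). For integrable connections over K\"ahler surfaces, Daskalopoulos and Wentworth identified the limit by complex geometry (cf.~\cite{DW1,DW2}). We settle the question for all initial connections when the metric is real analytic. This covers, for instance, the round sphere and all Einstein four-manifolds.

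\begin{thm}[Convergence]\label{thm:main}
Let $(X,g)$ be real analytic and of dimension four, and let $A(s)$, $s\geq0$, be a smooth solution of \eqref{eq:flow}. Then
\[
\int_0^\infty\|\partial_sA\|_{L^2(X)}\,ds<\infty.
\]
There are a finite set $\Sigma\subseteq X$, numbers $m_x>0$ for $x\in\Sigma$, and a Yang--Mills connection $A_\infty$ on $P|_{X\setminus\Sigma}$ such that, as $s\to\infty$, we have $A(s)\to A_\infty$ in $L^2(X)$ and in $C^\infty_{\mathrm{loc}}(X\setminus\Sigma)$, and
\[
|F_{A(s)}|^2\dvol\rightharpoonup\mu_\infty\coloneqq|F_{A_\infty}|^2\dvol+\sum_{x\in\Sigma}m_x\delta_x.
\]
\end{thm}

By \cite{U2}, $A_\infty$ extends to a smooth Yang--Mills connection on a possibly different bundle over $X$. We define the {\bf Morse stratum} $\mathcal C_c\subseteq\A(P)$ to be the set of initial connections for which $\YM(A(s))\to c$. The following is a four-dimensional counterpart of the retraction of Morse strata onto critical sets in \cite{Das,Rade}.

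\begin{thm}[Morse strata]\label{thm:strata}
Let $(X,g)$ be as in Theorem \ref{thm:main}. For every $c\geq0$ the sets $\bigcup_{c'\leq c}\mathcal C_{c'}$ and $\bigcup_{c'<c}\mathcal C_{c'}$ are open in the $C^\infty$ topology. On their difference $\mathcal C_c$ the map $A(0)\mapsto(A_\infty,\mu_\infty)$ is continuous, with respect to $L^2$-convergence of $A_\infty$ and weak convergence of $\mu_\infty$.
\end{thm}

We make no assertion about metrics which are merely smooth, nor about uniqueness of the rescaled bubbles.

The obstacle is that the \L ojasiewicz--Simon inequality degenerates along a bubbling sequence. Near a bubble tree one can reduce $\YM$ to a function of finitely many parameters, in the spirit of Taubes (cf.~\cite{Taubes}). However, the length $T$ of a neck enters this function through a series in $e^{-T}$ and $T$ which need not converge, and the lengths of different necks can be related in any way. We show that these series obey Gevrey estimates, because the spectrum of the curl operator on $S^3$ consists of integers. For functions built from such series a \L ojasiewicz inequality with exponent less than one can fail (cf.~Remark \ref{rem:logs}), while exponent one does not bound the length of flow lines. We prove an inequality which improves on exponent one by a product of iterated logarithms, and this suffices.

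Neck expansions for Yang--Mills connections were obtained to leading order in \cite{Yin,WY,Gauvrit}, and the preprint \cite{Feehan2} applies the \L ojasiewicz--Simon inequality to bubbling sequences of critical points. For related two-dimensional problems, gradient inequalities near special bubble trees appear in \cite{Topping,MRS,RWW}. Our finite-dimensional argument borrows several ideas. These are the quasianalyticity of Dulac maps (cf.~\cite{Ily,KRS,GKS}), the use of Gevrey classes in tame geometry (cf.~\cite{DS}), elimination by Weierstrass preparation over valued fields (cf.~\cite{DD,CL}), and Kurdyka's form of the gradient inequality (cf.~\cite{Kurdyka}). We prove the versions we need.

The article is organized as follows. In \textsection\ref{sec:length} we derive both theorems from a reduction theorem and a finite-dimensional inequality. In \textsection\ref{sec:compactness} we cut $X$ into thick pieces and necks. The necks are analysed in \textsection\ref{sec:necks}, and the reduction theorem is proved in \textsection\ref{sec:fredholm}. The finite-dimensional inequality is the subject of \textsection\ref{sec:gradient}, which involves no gauge theory.

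\section{The length of flow lines}\label{sec:length}

From now on $(X,g)$ is as in Theorem \ref{thm:main}.

\subsection{Standard estimates}
Along \eqref{eq:flow} we have $\frac d{ds}\YM(A)=-\|\partial_sA\|_{L^2}^2$ and, for $\chi\in C^1(X)$,
\begin{equation}\label{eq:localenergy}
\Big|\frac d{ds}\int_X\chi|F_A|^2\Big|\leq2\|\chi\|_{L^\infty}\|\partial_sA\|_{L^2}^2+C\|d\chi\|_{L^\infty}\|F_A\|_{L^2}\|\partial_sA\|_{L^2}.
\end{equation}
We use $\eps$-regularity in the following form (cf.~\cite[\textsection3]{W1}, \cite[\textsection3]{W2}). There are $\eps_0,R_0\in(0,1]$ and constants $C_k$ such that if $R\leq R_0$ and $\int_{B_{2R}(x)}|F_A|^2\leq\eps\leq\eps_0$ at all times in $[s-R^2,s]$, then at $(s,x)$
\begin{equation}\label{eq:epsreg}
R^{2+k}|\nabla_A^kF_A|\leq C_k\sqrt\eps,\qquad R^{3+k}|\nabla_A^k\partial_sA|\leq C_k\Big(\int_{s-R^2}^s\|\partial_sA\|_{L^2}^2\Big)^{\frac12}.
\end{equation}

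\subsection{The main estimate}
Let $\log_r$ denote the $r$-fold iterated logarithm. For large $x$ we set
\[
\omega_0(x)=x^2,\qquad\omega_{r+1}(x)=x\,\omega_r(\log x).
\]
Then $\omega_{r+1}=o(\omega_r)$, and the derivative of $1/\log_r$ is $-1/\omega_r$.

\begin{thm}\label{thm:key}
For every $c\geq0$ there are $r\in\mathbb N$ and $\eps_c>0$ with the following property. If a smooth solution of \eqref{eq:flow} on $[0,2]$ satisfies $\YM(A(0))<c+\eps_c$ and $h\coloneqq\YM(A(2))-c>0$, then
\[
h\,\omega_r\big(\log\tfrac1h\big)\leq\big(\YM(A(0))-\YM(A(2))\big)^{\frac12}.
\]
\end{thm}

The proof compares $\YM$ with functions of the following kind.

\begin{definition}\label{def:dulac}
A holomorphic map $\cN$ from $\{\Re T>C,\ |\Im T|<\Re T\}$ to a complex Banach space $E$ is a {\bf Dulac function} if there are $E$-valued polynomials $\mathsf p_j$, with $\mathsf p_0\eqqcolon\cN(\infty)$ constant, such that
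\begin{equation}\label{eq:dulac}
\Big\|\cN(T)-\sum_{j<n}\mathsf p_j(T)e^{-jT}\Big\|\leq(n|T|)^{Cn}e^{-n\Re T}
\end{equation}
whenever $n\geq1$ and $\Re T\geq C\log(n|T|)$. A function is of {\bf Dulac type} if it has the form
\[
f(z,T)=\Phi\big(z,\cN_1(T_1),\ldots,\cN_m(T_m)\big),\qquad m\geq0.
\]
Here $z$ is a finite-dimensional variable, the $\cN_j$ are Dulac functions, and $\Phi$ is holomorphic near $(0,\cN_1(\infty),\ldots,\cN_m(\infty))$. We write $f_\infty$ for the value of $\Phi$ at this point, and for real $T$ we set
\[
|\nabla f|\coloneqq|\partial_zf|+\sum_je^{T_j/8}|\partial_{T_j}f|.
\]
\end{definition}

\begin{thm}[Reduction]\label{thm:reduction}
Let $A_n(s)$, $s\in[0,2]$, be smooth solutions of \eqref{eq:flow} with $\YM(A_n(0))\to c$ and $\YM(A_n(0))-\YM(A_n(2))\leq\delta_n^2$, where $0<\delta_n\to0$. After passing to a subsequence, there are a function $f$ of Dulac type and real points $(z_n,T_n)$, with $z_n\to0$ and all $T_{j,n}\to\infty$, such that
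\[
f(z_n,T_n)=\YM(A_n(2))+O(\delta_n^2),\qquad|\nabla f|(z_n,T_n)=O(\delta_n).
\]
\end{thm}

\begin{thm}[Gradient inequality]\label{thm:gradient}
Let $f$ be of Dulac type. There is a constant $C$ such that
\[
|f-f_\infty|\;\omega_{m+2}\Big(\log\frac1{|f-f_\infty|}\Big)\leq C|\nabla f|
\]
at all real points with $|z|<C^{-1}$, all $T_j>C$, and $f\neq f_\infty$.
\end{thm}

\begin{rem}\label{rem:logs}
Let $f=e^{-T}(zT-1)$. Along the curve $z=1/(T-1)$ we have $\partial_Tf=0$, $f=ze^{-T}$ and $|\nabla f|=T(T-1)f$. Hence no inequality $|f|^\theta\leq C|\nabla f|$ with $\theta<1$ holds.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Assume that the statement fails for $r=n$ and arbitrarily small $\eps_c$, for every $n$. We obtain a sequence as in Theorem \ref{thm:reduction} for which $h_n=\YM(A_n(2))-c$ is positive and
\[
\delta_n=o\big(h_n\omega_r(\log\tfrac1{h_n})\big)\qquad\text{for every fixed }r.
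\]
In particular $\delta_n^2=o(h_n)$. Theorem \ref{thm:reduction} then gives $f_\infty=c$, $f(z_n,T_n)-f_\infty=(1+o(1))h_n$ and $|\nabla f|(z_n,T_n)=O(\delta_n)$. This contradicts Theorem \ref{thm:gradient}.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $c=\lim\YM(A(s))$ and choose $s_0$ with $\YM(A(s_0))<c+\eps_c$. Set
\[
h_j=\YM(A(s_0+2j))-c,\qquad\delta_j=(h_j-h_{j+1})^{\frac12},\qquad\psi(h)=\frac1{\log_{r+1}(1/h)}.
\]
If $h_{j+1}>h_j/2$, then Theorem \ref{thm:key} says that $\delta_j\psi'(h_{j+1})\geq1$. Since $\psi'\geq\frac12\psi'(h_{j+1})$ on $[h_{j+1},h_j]$, it follows that $\delta_j\leq2(\psi(h_j)-\psi(h_{j+1}))$. If $h_{j+1}\leq h_j/2$, then $\delta_j\leq4(\sqrt{h_j}-\sqrt{h_{j+1}})$. Therefore
\begin{equation}\label{eq:length}
\int_{s_0}^\infty\|\partial_sA\|_{L^2}\,ds\leq\sqrt2\sum_j\delta_j\leq6\big(\psi(h_0)+\sqrt{h_0}\big).
\end{equation}
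Thus $A(s)$ converges in $L^2$. By \eqref{eq:localenergy} the measures $|F_{A(s)}|^2\dvol$ converge weakly to a measure $\mu_\infty$. Let $\Sigma$ be the set of its atoms of mass at least $\eps_0$. On a compact subset of $X\setminus\Sigma$, the estimates \eqref{eq:epsreg} hold with a fixed $R$ for all large $s$. Since $\sum\delta_j<\infty$, the supremum of $|\nabla_A^k\partial_sA|$ over this subset is integrable in $s$. By induction on $k$, the connections $A(s)$ converge there in every $C^k$. The limit is a Yang--Mills connection, and $\mu_\infty$ has the asserted form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strata}]
For fixed $s$ the connection $A(s)$ depends continuously on $A(0)$ (cf.~\cite{DaW}). Hence $\bigcup_{c'<c}\mathcal C_{c'}$ is open. Theorem \ref{thm:key}, applied on $[s,s+2]$ with $s\to\infty$, shows that $\mathcal C_{c'}$ is empty for $c<c'<c+\eps_c$. Hence $\bigcup_{c'\leq c}\mathcal C_{c'}$ is open, too. Given $A(0)\in\mathcal C_c$ and $0<\eta<\eps_c$, choose $s_0$ with $h_0<\eta$. The same inequality holds for all nearby initial connections. For those in $\mathcal C_c$, the estimates \eqref{eq:length} and \eqref{eq:localenergy} bound the change of $A$ and of $\int\chi|F_A|^2$ after time $s_0$ by a quantity which tends to zero with $\eta$. This proves continuity.
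\end{proof}

\section{Compactness}\label{sec:compactness}

We fix a sequence as in Theorem \ref{thm:reduction} and pass to subsequences without comment. We also fix $0<\eps\leq\eps_0/2$, small in terms of $(X,g)$ and $G$.

\begin{lem}\label{lem:times}
There are $s_n\in[1,2]$ such that $A_n\coloneqq A_n(s_n)$ and $\sigma_n\coloneqq d_{A_n}^{\ast}F_{A_n}$ satisfy $\|\sigma_n\|_{L^2(X)}\leq C\delta_n$, and the following holds for large $n$. If $R\leq R_0$ and $\int_{B_{3R}(x)}|F_{A_n}|^2\leq\eps$, then at $x$
\[
R^{2+k}|\nabla_{A_n}^kF_{A_n}|\leq C_k\sqrt\eps,\qquad R^{3+k}|\nabla_{A_n}^k\sigma_n|\leq C_kR\,\delta_n.
\]
\end{lem}

\begin{proof}
The Hardy--Littlewood maximal inequality gives $s_n\in[1,2]$ such that $\int_{s_n-R^2}^{s_n}\|\partial_sA_n\|_{L^2}^2\leq CR^2\delta_n^2$ for all $R\leq1$. Letting $R\to0$ proves the first claim. By \eqref{eq:localenergy} we have $\int_{B_{2R}(x)}|F_{A_n(s)}|^2\leq\eps+C\delta_n$ for $s\in[s_n-R^2,s_n]$. Now apply \eqref{eq:epsreg}.
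\end{proof}

Note that $\YM(A_n)=\YM(A_n(2))+O(\delta_n^2)$. Put $\mu_n=|F_{A_n}|^2\dvol$. We identify tangent spaces with $\R^4$ by local real analytic orthonormal frames.

\begin{lem}\label{lem:tree}
There is a rooted tree with edges $j=1,\ldots,m$, and there are points $x_j$ and radii $r_j'<r_j\leq\eps$, depending on $n$, with the following properties.
\begin{itemize}
\item[(i)] $T_{j,n}\coloneqq\log(r_j/r_j')\to\infty$ and $\mu_n\big(B_{2r_j}(x_j)\setminus B_{r_j'/2}(x_j)\big)\leq\eps$.
\item[(ii)] For the edges at the root, $r_j$ is constant, $y_j\coloneqq x_j$ converges, and the balls $B_{3r_j}(x_j)$ are disjoint. For the children $i$ of an edge $j$, the ratio $r_i/r_j'$ is constant, $y_i\coloneqq\exp_{x_j}^{-1}(x_i)/r_j'$ converges, and the balls $B_{3r_i}(x_i)$ are disjoint and contained in $B_{r_j'/2}(x_j)$.
\item[(iii)] Remove from $X$ the annuli $er_j'<\operatorname{dist}(x_j,\cdot)<r_j/e$, and rescale the component directly inside the $j$-th annulus by $1/r_j'$. All balls of some fixed radius centred in the resulting pieces have $\mu_n$-mass at most $\eps$.
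\end{itemize}
\end{lem}

\begin{proof}
Let $\mu$ be a weak limit of $\mu_n$. For each atom $x$ of mass $M\geq\eps$ choose a small $r$ with $\mu(\overline B_{4r}(x))<M+\eps/4$. Among the closed balls with centre in $\overline B_r(x)$ and $\mu_n$-mass at least $M-\eps/2$, take one of least radius. Its centre $x_j$ tends to $x$ and its radius tends to zero. Let $r_j'$ be eight times this radius, and let $r_j=r$. Then (i) holds.

Now rescale by $1/r_j'$ about $x_j$. By minimality, every atom of the limit measure on $\R^4$ has mass at most $M-\eps/2$. Those of mass at least $\eps$ lie in $\overline B_{1/8}$, and we repeat the construction at each of them. The masses drop by $\eps/2$ at each stage, so the process stops. On the remaining pieces all atoms have mass less than $\eps$, which gives (iii).
\end{proof}

The $j$-th {\bf neck} is the cylinder $[0,T_j]\times S^3$, embedded by
\[
(t,\vartheta)\mapsto\exp_{x_j}(\varrho\vartheta),\qquad\varrho=r_je^{-t}.
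\]
On it $\varrho^{-2}g=dt^2+g_{x_j,\varrho}$, where the metric $g_{x,\varrho}$ on $S^3$ is real analytic in $(x,\varrho)$ and round for $\varrho=0$. The union of the pieces in (iii) is the {\bf thick part}. It meets each neck in the two {\bf collars} $t\leq1$ and $t\geq T_j-1$.

We treat $p=(y_j,\lambda_j)_j$, where $\lambda_j=e^{-T_j}$, as a free parameter near its limit $p_\infty$, keeping the constants in (ii) fixed. All $x_j$ and $r_j$ are real analytic functions of $p$, including at $\lambda=0$. The same is true of the rescaled metrics in the charts $v\mapsto\exp_{x_j}(r_j\lambda_jv)$, and of the polar coordinates about the children of $j$ in these charts. Let $Z$ denote the thick part at $p_\infty$. We identify it with the thick part at $p$ by the map which preserves the collar coordinates near the collars and is the identity away from them, interpolating linearly in analytic charts with fixed cut-off functions. We obtain metrics $g_p$ on $Z$. Since $g$ is real analytic, $p\mapsto g_p$ extends holomorphically to a complex neighbourhood of $p_\infty$, with values in every $C^k(Z)$.

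By conformal invariance we may compute with $g_p$ on $Z$ and with the cylindrical metrics on the necks.

\section{Long cylinders}\label{sec:necks}

\subsection{The equations in Coulomb gauge}
In this section adjoints and mean values on $S^3$ refer to the round metric. By Lemma \ref{lem:times}, the curvature of $A_n$ is $O(\sqrt\eps)$ in each $C^k$ on a slightly extended neck. As $S^3$ is simply connected, Uhlenbeck's theorem \cite{U1} and the implicit function theorem provide on each slice a gauge in which the connection form $a$ is coclosed and $O(\sqrt\eps)$ in each $C^k$. This gauge is unique up to a constant in $G$ and can be chosen smoothly in $t$. Solving an ordinary differential equation for the constants, we arrange that
\[
A_n=a+\varphi\,dt,\qquad d^{\ast}a=0,\qquad\int_{S^3}\varphi=0.
\]
The electric field is $\mathcal E=\dot a-d_a\varphi$. The identity $d^{\ast}d_a\varphi=-d^{\ast}\mathcal E$ shows that $(a,\varphi)$ is uniformly bounded in every $C^k$.

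The energy of a slice is $\mathfrak e=\frac12\int_{S^3}\big(\langle\eta,K\eta\rangle+\langle F_a,MF_a\rangle\big)$, where $\eta=K^{-1}\mathcal E$. Here $K$ and $M$ are bundle endomorphisms which are analytic in $(x,\varrho)$ and equal to the identity for $\varrho=0$. Up to a uniformly bounded bundle isomorphism, the components of $d_{A_n}^{\ast}F_{A_n}$ are
\[
\sigma^0=-d_a^{\ast}\eta,\qquad\sigma^1=-\dot\eta-[\varphi,\eta]+d_a^{\ast}MF_a.
\]
We again write $\sigma_n$ for this pair. Lemma \ref{lem:times} gives $\|\sigma_n(t)\|_{H^6(S^3)}\leq C\delta_ne^{-t}$.

Let $\Pi$ be the projection onto coclosed forms, and write $\eta=\pi+d\psi$ with $\pi=\Pi\eta$ and $\psi$ of mean zero. For small $a$ the conditions
\[
d_a^{\ast}\eta+\sigma^0\ \text{is constant},\qquad d^{\ast}(d_a\varphi+K\eta)=0
\]
determine $\psi$ and $\varphi$ as linear functions of $(\pi,\sigma^0)$. We are left with the system
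\begin{equation}\label{eq:system}
\dot a=d_a\varphi+K\eta,\qquad\dot\pi=\Pi\big(d_a^{\ast}MF_a-[\varphi,\eta]-\sigma^1\big),\qquad\dot\varrho=-\varrho.
\end{equation}
We now regard $\sigma$ as a given source. Every solution of \eqref{eq:system} defines a connection $a+\varphi\,dt$ with electric field $K\eta$, and hence with energy $\int\mathfrak e\,dt$. We complexify all spaces and extend all pairings bilinearly.

On coclosed $1$-forms on $S^3$ the operator $\Lambda=(d^{\ast}d)^{1/2}$ has spectrum $\{2,3,\ldots\}$ (cf.~\cite{Folland}). Put
\[
w_+=(a-\Lambda^{-1}\pi,\varrho),\qquad w_-=a+\Lambda^{-1}\pi,
\]
and let $V_\alpha$ be the space of $w=(w_+,w_-)$ of class $H^{5+\alpha}$. Then \eqref{eq:system} becomes
\[
\dot w=Lw+Q,\qquad Q=B(w,\sigma,x)w+B'(w,\sigma,x)\sigma.
\]
The operator $L$ is self-adjoint. Its eigenvalues are negative integers on the $w_+$-part and positive integers on the $w_-$-part. The maps $B$ and $B'$ are bounded and holomorphic for small $(w,\sigma)\in V_{1/2}\times H^6$ and $x$ in a complex neighbourhood of a chart. They take values in $\mathcal L(V_1,V_0)$ and $\mathcal L(H^6,V_0)$, and $B(0,0,x)=0$.

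Indeed, for small $a\in H^{11/2}$ the map $(\pi,\sigma^0)\mapsto(\eta,\varphi)$ is bounded from $H^k\times H^6$ to $H^k\times H^{k+1}$ for $4\leq k\leq5$, and each term of \eqref{eq:system} is linear in its factor of highest order. Likewise $\mathfrak e$ is holomorphic on the same set and is $O(\|w\|_{1/2}^2+\|\sigma\|^2)$.

\subsection{The boundary value problem}
For a large real number $\ell$ and a function $\beta$ on $[0,\ell]$ we consider
\begin{equation}\label{eq:bvp}
\dot w=\beta(Lw+Q),\qquad w_+(0)=\xi_+,\qquad w_-(\ell)=\xi_-.
\end{equation}
For positive $\beta$ this describes a neck of length $\int\beta$. The {\bf output} of \eqref{eq:bvp} is the map
\[
(\xi,x)\mapsto\Big(a(1),\ a(\ell-1),\ \int_1^{\ell-1}\beta\,\mathfrak e\,dt\Big)\in H^{11/2}\times H^{11/2}\times\C.
\]
We view it as an element of the Banach space of bounded holomorphic maps of $(\xi,x)$. Fix a smooth real function $\chi$ with support in $[-1,1]$ and integral one.

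\begin{prop}\label{prop:neck}
There are $\eps_1,\eps_2>0$ such that the following holds for all large $\ell$. Let $\|\xi\|_{1/2}<\eps_1$, $\|\sigma(t)\|_{H^6}\leq\eps_1e^{-t}$, and $\beta=1+\nu\chi(t-\ell/2)$ with $|\nu|<\eps_1$.
\begin{itemize}
\item[(i)] Problem \eqref{eq:bvp} has a unique solution with $\sup\|w\|_{1/2}<\eps_2$. The solution and the output are holomorphic in all data and bounded uniformly in $\ell$.
\item[(ii)] Their derivatives with respect to $\nu$ are $O(e^{-\ell/8})$, the solution being measured in $C^0(V_{1/2})$.
\item[(iii)] There is a Dulac function $\cN$ such that for $\sigma=0$ the output equals $\cN(\ell+\nu)$.
\end{itemize}
\end{prop}

\begin{proof}
We proceed in four steps.
\setcounter{step}{0}

\begin{step}
We prove (i) and (ii).
\end{step}

For $\gamma\in\{0,\frac14\}$ put $\varpi=e^{\gamma\min(t,\ell-t)}$ and $\|w\|_{W_\gamma}=\|\varpi w\|_{L^2(V_1)}+\|\varpi w\|_{C^0(V_{1/2})}$. Let $\beta$ be bounded and measurable with $\Re\beta\geq\frac12$. On the eigenspace of $L$ with eigenvalue $\pm k$, the Green kernel of $\frac d{dt}-\beta L$ has modulus at most $e^{-k|t-t'|/2}$. By Young's inequality,
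\begin{equation}\label{eq:linear}
\|w\|_{W_\gamma}\leq C\big(\|\xi\|_{1/2}+\|\varpi(\dot w-\beta Lw)\|_{L^2(V_0)}\big)
\end{equation}
with $C$ independent of $\ell$ and $\beta$. Since $\|B\|\leq C(\|w\|_{1/2}+\|\sigma\|)$, the contraction principle in a small ball of $W_{1/4}$ gives a solution which is holomorphic in the data. By \eqref{eq:linear}, every solution with $\sup\|w\|_{1/2}<\eps_2$ lies in this ball. This proves (i).

The derivative $\partial_\nu w$ solves the linearized problem with zero boundary data and source $\chi(t-\ell/2)(Lw+Q)$. The bound in $W_{1/4}$ shows that this source is $O(e^{-\ell/8})$ in $L^2(V_0)$. Now \eqref{eq:linear} with $\gamma=0$ gives (ii).

\begin{step}
Let $\sigma=0$ and $\kappa=\frac1{24}$. The output for $\beta=1$, as a function of the length, extends to a bounded holomorphic function $\cN$ on the set where $\Re T$ is large and $|\Im T|\leq e^{\kappa\Re T}$.
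\end{step}

Let $J=[\ell/3,2\ell/3]$. Consider the convex open set of $\beta\in L^\infty(J)$ with $\operatorname{ess\,inf}\Re\beta>\frac12$ and $\|\beta\|_{L^\infty}<e^{\kappa\ell}$, and extend each $\beta$ by $1$. For $\gamma=\frac14$ we have $\varpi\geq e^{2\kappa\ell}$ on $J$. As $Q$ and $\mathfrak e$ are quadratic in $w$, one factor $\varpi^{-1}$ absorbs $\beta$. So the contraction argument applies uniformly, and the output is a bounded holomorphic function of $\beta$.

For real $\beta$ the output depends only on $T=\int_0^\ell\beta$, by reparametrization and uniqueness. By the identity theorem, its derivative in directions of mean zero vanishes for all $\beta$. By convexity it is therefore a holomorphic function of $T$. The functions obtained for different $\ell$ are defined on convex sets symmetric about the real axis, and they agree on this axis. Hence they patch together.

\begin{step}
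Let $\Delta\cN(T)=\cN(T+2\pi i)-\cN(T)$ and $c_0=\kappa/2$. If $\Re T$ is large and $k,|\Im T|\leq e^{c_0\Re T}$, then
\begin{equation}\label{eq:differences}
\|\Delta^k\cN(T)\|\leq Ce^{-c_0k\Re T}.
\end{equation}
\end{step}

Put $\ell=\Re T$. Divide a unit interval in $J$ into intervals $I_l=[t_l,t_l+\frac1k]$, $l=1,\ldots,k$. Let $\beta_0$ equal $1+i\Im T$ on a disjoint unit interval in $J$, and $1$ elsewhere. For $\zeta\in\{0,1\}^k$ the coefficient $\beta_0+2\pi ik\sum\zeta_l\mathbf 1_{I_l}$ has output $\cN(T+2\pi i\sum\zeta_l)$.

The operator $U(t)=e^{2\pi ik(t-t_l)L}$ is unitary on each $V_\alpha$. It is the identity at both ends of $I_l$, because $L$ has integer spectrum. We substitute $w=U^{\zeta_l}v$ on $I_l$ and $w=v$ elsewhere. On $I_l$ the equation becomes
\[
\dot v=Lv+(1-\zeta_l)Q(v)+\zeta_l(1+2\pi ik)U^{-1}Q(Uv),
\]
and the energy integrand becomes $(1-\zeta_l)\mathfrak e(v)+\zeta_l(1+2\pi ik)\mathfrak e(Uv)$.

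These expressions make sense for complex $\zeta_l$. For $|\zeta_l|\leq e^{\kappa\ell}$ their coefficients are $O(e^{3\kappa\ell/2})$, which $\varpi^{-1}$ still absorbs. Thus the output extends to a holomorphic function on this polydisc, bounded independently of $k$ and $\ell$. The integral of its derivative $\partial_{\zeta_1}\cdots\partial_{\zeta_k}$ over $[0,1]^k$ is $\Delta^k\cN(T)$. Cauchy's estimate bounds it by $C(e^{\kappa\ell}-1)^{-k}$.

\begin{step}
We prove (iii).
\end{step}

Given $n\geq1$, let $k=\lceil(n+1)/c_0\rceil$ and form the Newton polynomial
\[
H(T,S)=\sum_{l<k}\binom{(S-T)/2\pi i}{l}\Delta^l\cN(T).
\]
It satisfies $H(S,S)=\cN(S)$ and
\begin{equation}\label{eq:newton}
H(T+2\pi i,S)-H(T,S)=\binom{(S-T)/2\pi i-1}{k-1}\Delta^k\cN(T).
\end{equation}
Fix $S$ and put $x_1=C_1\log(n|S|)$. Here $C_1$ is so large that \eqref{eq:differences} holds up to order $k$ for $\Re T\geq x_1$ and $|\Im(T-S)|\leq\pi$. Assume $\Re S\geq x_1+1$. We integrate $H(T,S)$ against the $2\pi i$-periodic kernel
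\[
\frac{e^{n(T-S)}}{e^{T-S}-1}=\sum_{j<n}e^{j(T-S)}+\frac1{e^{T-S}-1}
\]
around the rectangle $x_1\leq\Re T\leq R$, $|\Im(T-S)|\leq\pi$. The result is $2\pi i\,\cN(S)$.

Since $|\binom yl|\leq(1+|y|)^l$, the left side of the rectangle contributes at most $(C|S|)^ke^{n(x_1-\Re S)}$. By \eqref{eq:differences} and \eqref{eq:newton}, the two horizontal sides together contribute at most
\[
\int_{x_1}^\infty C^k(|S|+y)^ke^{-c_0ky}e^{n(y-\Re S)}\,dy\leq(Ck|S|)^ke^{-n\Re S}.
\]
On the right side, the last term of the kernel contributes nothing as $R\to\infty$. For $j<n$, the integrals $\frac1{2\pi i}\int H(T,S)e^{jT}dT$ over this side converge, by Cauchy's theorem and the same horizontal estimate. By \eqref{eq:differences} and \eqref{eq:newton}, the limits do not change if we translate the side vertically or increase $k$. They are therefore polynomials $\mathsf p_j(S)$ independent of $n$, and \eqref{eq:dulac} follows. Since $\cN$ is bounded, the case $n=1$ shows that $\mathsf p_0$ is constant.
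\end{proof}

For $\eps$ small enough, the restriction of $A_n$ to the $j$-th neck is the solution of Proposition \ref{prop:neck} with $\ell=T_{j,n}$, $\nu=0$, source $\sigma_n$, and boundary data $\xi_{j,n}$ of norm at most $\eps_1/2$. These data are bounded in every Sobolev space, so we may assume that they converge.

\section{Fredholm theory and reduction}\label{sec:fredholm}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
We embed $A_n$ into a finite-dimensional family of connections on $X$. All auxiliary subspaces and projections below are chosen real, so that real parameters give real connections.
\setcounter{step}{0}

\begin{step}
We parametrize the solutions on the thick part.
\end{step}

By Lemmas \ref{lem:times} and \ref{lem:tree} and Uhlenbeck compactness, the connections $A_n|_Z$ converge smoothly, after bundle isomorphisms, to a $g_{p_\infty}$-Yang--Mills connection $A_\ast$. The transition functions to the neck gauges are bounded in every $C^k$ near the collars. We may therefore choose the isomorphisms such that on the collars the neck gauges agree with one fixed trivialization.

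By the implicit function theorem there are gauge transformations $u_n\to1$, equal to $1$ on $\partial Z$, such that $b_n=u_n^{\ast}A_n-A_\ast$ satisfies $d_{A_\ast}^{\ast}b_n=0$. If $m=0$ this is the usual local slice theorem. In this gauge and for the metric $g_{p_n}$, the form $\sigma_n/\delta_n$ is bounded in $H^8(Z)$.

Let $\iota\colon\partial Z\to Z$ be the inclusion. For $A=A_\ast+b$ with $b\in H^6(Z)$ consider
\begin{equation}\label{eq:thick}
d_A^{\ast_{g_p}}F_A+d_{A_\ast}d_{A_\ast}^{\ast}b=\sigma+o,\qquad\iota^{\ast}A=\alpha,\qquad(d_{A_\ast}^{\ast}b)|_{\partial Z}=0.
\end{equation}
The linearization in $b$ at $(0,p_\infty)$ is the Hodge Laplacian with relative boundary conditions, up to terms of lower order. It is a Fredholm operator to $H^4\times H^{11/2}\times H^{9/2}$ (cf.~\cite{Schwarz}), and its boundary part is surjective. It becomes surjective if we let the additional unknown $o$ range over a suitable finite-dimensional space of smooth forms.

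The implicit function theorem now parametrizes all nearby solutions holomorphically as $b=b(\alpha,p,\sigma,\zeta)$. Here $\zeta$ is finite-dimensional and $\sigma\in H^8(Z)$. Among these solutions are the $b_n$, with $o=0$. By interior regularity the solutions are bounded in $H^{10}$ on compact subsets of the interior, and so depend holomorphically on the parameters in this norm, too.

\begin{step}
We match the thick part with the necks.
\end{step}

The slices $t=0$ and $t=T_j$ lie in the interior of $Z$. Restrict $A_\ast+b$ and its electric field to each of them. Apply the unique gauge transformation $\exp\phi$, with $\phi$ small and of mean zero, which makes the connection form coclosed. Then apply a constant gauge transformation $\exp\rho$, and form $a-\Lambda^{-1}\pi$ at $t=0$ and $a+\Lambda^{-1}\pi$ at $t=T_j$. This defines a holomorphic map $\mathcal W(b,p,\rho)$ with values in $H^7$. Since $u_n\to1$, there are $\rho_n\to0$ such that $\mathcal W(b_n,p_n,\rho_n)$ consists of the boundary data of $A_n$ on the necks.

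From now on we set the $\varrho$-component of $\xi_{j,+}$ equal to $r_j(p)$, and let $\xi$ denote the remaining boundary data. Let $\theta_j$ be a free variable near $\cN_j(\infty)$ in the Banach space of outputs. Let $\alpha(\xi,p,\theta)$ collect the first two components of all $\theta_j(\xi_j,x_j(p))$. We consider the equation
\begin{equation}\label{eq:matching}
\xi=\mathcal W\big(b(\alpha(\xi,p,\theta),p,\sigma,\zeta),p,\rho\big).
\end{equation}
It is satisfied by the data of $A_n$, and hence by their limit. The $\xi$-derivative of the right-hand side is compact, because $H^7\subseteq H^{11/2}$ is compact. So the linearization of \eqref{eq:matching} in $\xi$ at the limit is Fredholm. We project \eqref{eq:matching} onto its range and solve. This yields a holomorphic family $\xi=\xi(z,\lambda,\theta,\sigma)$ which contains all nearby solutions of \eqref{eq:matching}. The finite-dimensional variable $z$, centred at the limit, consists of $y$, $\zeta$, $\rho$, and a coordinate on the kernel.

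Let $\Phi(z,\lambda,\theta,\sigma)$ be the $g_p$-energy of the resulting connection $A_\ast+b$ on $Z$, plus the third components of all $\theta_j(\xi_j,x_j(p))$. This is a holomorphic function. Each $(e^{-T},\cN_j(T))$ is a Dulac function, so
\[
f(z,T)\coloneqq\Phi\big(z,(e^{-T_j})_j,(\cN_j(T_j))_j,0\big)
\]
is of Dulac type.

\begin{step}
We restore the source.
\end{step}

Let $\cN_{j,n}(\nu_j,\mu)$ be the output in Proposition \ref{prop:neck} for $\ell=T_{j,n}$, $\nu=\nu_j$, and source $\mu\sigma_n/\delta_n$. Set
\[
f_n(z,\nu,\mu)\coloneqq\Phi\big(z,(e^{-T_{j,n}-\nu_j})_j,(\cN_{j,n}(\nu_j,\mu))_j,\mu\sigma_n/\delta_n\big).
\]
On a polydisc independent of $n$, the functions $f_n$ and $e^{T_{j,n}/8}\partial_{\nu_j}f_n$ are holomorphic and uniformly bounded, by Proposition \ref{prop:neck}. Moreover $f_n(z,\nu,0)=f(z,T_n+\nu)$. The connection $A_n$ corresponds to a real point $(z_n,0,\delta_n)$ with $z_n\to0$, and $f_n(z_n,0,\delta_n)=\YM(A_n)$.

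\begin{step}
At the point $(z_n,0,\delta_n)$ we have
\begin{equation}\label{eq:firstvar}
|\partial_zf_n|+|\partial_\mu f_n|+\sum_je^{T_{j,n}/8}|\partial_{\nu_j}f_n|\leq C\delta_n.
\end{equation}
\end{step}

Glue the cylinders $[1,T_{j,n}-1]\times S^3$ to $Z$. For real parameters the resulting manifold carries the connection which is $A_\ast+b$ on $Z$ and $a+\beta\varphi\,dt$ on the cylinders. Its tangential components agree along the interfaces, by the boundary condition in \eqref{eq:thick}. The manifold is mapped homeomorphically onto $X$ by the identifications of \textsection\ref{sec:compactness} on $Z$ and by $(t,\vartheta)\mapsto\exp_{x_j}(\varrho(t)\vartheta)$ on the cylinders. This map is smooth on each piece and in the parameters. The number $f_n$ is the energy of our connection for the pull-back of $g$.

We differentiate in a real direction at $(z_n,0,\delta_n)$. Let $A'$ be the variation of the connection, transported back by $u_n$. Let $V$ be the variation of the homeomorphism, a Lipschitz vector field on $X$. The derivative of $f_n$ is
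\[
\int_X\langle\sigma_n,A'-\iota_VF_{A_n}\rangle\,\dvol.
\]
Indeed, the interface terms from integrating by parts cancel, because $F_{A_n}$ is smooth while $V$ and the tangential part of $A'$ are continuous.

For a variation of $z$ or $\mu$, the form $A'$ is uniformly bounded with respect to $g_{p_n}$ and the cylindrical metrics, and $|V|_g\leq C$. For a variation of $\nu_j$, both bounds improve by the factor $e^{-T_{j,n}/8}$. For $A'$ this follows from Proposition \ref{prop:neck} (ii) and the chain rule. For $V$ it holds because $\nu_j$ acts only through $\lambda_j$, and through $\beta$ at radii $O(e^{-T_{j,n}/2})$.

The term containing $A'$ is conformally invariant. We estimate it using $\sigma_n=O(\delta_n)$ on $Z$ and $\sigma_n=O(\delta_ne^{-t})$ on the cylinders. The other term is at most $C\|\sigma_n\|_{L^2(X)}\|F_{A_n}\|_{L^2(X)}\sup|V|_g$. This proves \eqref{eq:firstvar}.

\begin{step}
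We prove the theorem.
\end{step}

By Step 3 and Cauchy's estimates, \eqref{eq:firstvar} remains valid at $(z_n,0,\mu)$ for $0\leq\mu\leq\delta_n$. Taking $\mu=0$ gives $|\nabla f|(z_n,T_n)=O(\delta_n)$. Integrating $\partial_\mu f_n$ gives $f(z_n,T_n)=\YM(A_n)+O(\delta_n^2)$.
\end{proof}

\section{The gradient inequality}\label{sec:gradient}

It remains to prove Theorem \ref{thm:gradient}. Given a sequence of points at which it fails, we build a field of germs adapted to this sequence. We replace the sequence by a point with coordinates in that field, and then differentiate.

We fix a nonprincipal ultrafilter on $\mathbb N$. Limits of sequences, the symbols $O$, $o$, $\asymp$ for sequences, and the phrase ``for most $n$'' refer to it. For a complex Banach space $E$, we write $\cO(E)$ for the space of bounded holomorphic $E$-valued functions on a polydisc about the origin, which we shrink when necessary.

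\subsection{Fields of germs}

\begin{definition}\label{def:structure}
An {\bf asymptotic structure} consists of the following data. First, a sequence $t_n\in\R^d$. Second, a filter on $\C^d$ with a base of connected open sets, called {\bf cells}, whose sets of real points are connected and contain $t_n$ for most $n$. Third, a divisible group $\fM$ of holomorphic germs along the filter, called {\bf monomials}, which are positive at real points. Fourth, for each $E$, a set $\cS^\circ(E)$ of holomorphic $E$-valued germs which converge along the filter. We require symmetry under complex conjugation and the following properties.
\begin{itemize}
\item[(a)] The sets $\cS^\circ(E)$ contain the constants. They are closed under forming pairs, and under composition with maps which are holomorphic near the limit.
\item[(b)] Every monomial other than $1$ tends to $0$ or to $\infty$. Those tending to $0$ lie in $\cS^\circ(\C)$.
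\item[(c)] Every nonzero $U\in\cS^\circ(E)$ equals $\fm V$ with $\fm\in\fM$, $V\in\cS^\circ(E)$ and $\lim V\neq0$.
\end{itemize}
\end{definition}

We put $\cS(E)=\fM\cdot\cS^\circ(E)$ and $\cS=\cS(\C)$. In a factorization $\fm V$ as in (c) we call $\fm$ the {\bf leading monomial} and $V$ the {\bf normalization}. The axioms show that $\cS$ is a field and that $\cS(E)$ is a vector space over it. They also show that vanishing, boundedness and limits of elements, and signs of real elements, can be read off from the sequence $t_n$. The bounded elements of $\cS(E)$ are those of $\cS^\circ(E)$.

The valuation ring $\cS^\circ(\C)$ is Henselian, by (a) and the implicit function theorem. Its residue field is $\C$ and its value group is divisible. Hence $\cS$ is algebraically closed (cf.~\cite{EP}).

\begin{prop}\label{prop:tower}
Let $\tau_{1,n},\ldots,\tau_{k,n}$ be real sequences tending to $\infty$ with $\tau_{j-1,n}=o(\tau_{j,n})$. There is an asymptotic structure with real elements $\tau_j\in\cS$ such that $\tau_j(t_n)=\tau_{j,n}+O(1)$ and $e^{\alpha\tau_j}\in\fM$ for all $\alpha\in\R$, and such that the following holds. If $\cN$ is a Dulac function and $T$ is a real affine combination of the $\tau_j$ which tends to $+\infty$, then $\cN(T+\,\cdot\,)\in\cS^\circ(\cO(E))$.
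\end{prop}

\begin{proof}
We argue by induction on the {\bf level} $k$, starting from $d=0$, $\fM=\{1\}$ and $\cS^\circ(E)=E$. The coordinates of $\C^d$ will be some of the $\tau_j$. The monomials will be products of germs $e^{\alpha\tau_j}$ and of rational powers of certain germs $u_j$ with $u_j\to\infty$ and $u_j=O(\tau_j)$. Let $(\cS,\fM)$ be the structure of level $k-1$ and write $\tau=\tau_k$.
\setcounter{step}{0}

\begin{step}
We construct an asymptotic structure $(\cS',\fM')$ which contains $\cS$ and $\tau$.
\end{step}

One of the following alternatives holds along the sequence.
\begin{itemize}
\item[(0)] $\tau-a$ is bounded for some real $a\in\cS$.
\item[(I)] Case (0) fails, and for some real $a\in\cS$ the sequence $u=\pm(\tau-a)>0$ is not comparable to any monomial. Then $u\to\infty$. Also $u=O(\tau)$, since otherwise $u\asymp|a|$.
\item[(II)] Case (0) fails, and for every real $a\in\cS$ the sequence $|\tau-a|$ is comparable to a monomial.
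\end{itemize}
In case (0) we define $\tau\coloneqq a$. In the other cases $\tau$ becomes a new coordinate. Over a cell $D'$ of level $k-1$, and for small $\eps>0$, we impose $|\arg\tau|<\eps$ and in addition
\begin{equation}\label{eq:cells}
\begin{aligned}
&\text{(I)}&&|\arg u|<\eps,\quad|\fm_-|<\eps|u|,\quad|u|<\eps|\fm_+|,\\
&\text{(II)}&&|\tau-a|<\eps|\fm|.
\end{aligned}
\end{equation}
In (I), $\fm_\pm$ are any monomials with $\fm_-=o(u)$ and $u=o(\fm_+)$ along the sequence, and the last condition is omitted if there is no such $\fm_+$. In (II), $a\in\cS$ is any real element and $\fm$ any monomial with $\tau-a=o(\fm)$.

In cases (I) and (II) the real fibres over $D'$ are intervals with endpoints in $\cS\cup\{\infty\}$. They are nonempty along the sequence, and hence over all real points of a sufficiently small $D'$. So in each case the real points form a connected set. We take the component which contains them as a new cell. These cells form a filter base.

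In case (0) we keep $\cS$ and $\fM$.

In case (I) put $u_k=u$ and $\fM'=\fM\cdot u^{\mathbb Q}$. Let $\cS'^\circ(E)$ consist of all germs $U=\Phi(v,\xi_1,\ldots,\xi_l)$, where $v\in\cS^\circ(E_1)$, the $\xi_i\in\fM'$ tend to zero, and $\Phi$ is holomorphic near the limit. Properties (a) and (b) are clear, as $\fM$ is divisible. For (c), choose $\fm_\pm$ and $N$ such that each $\xi_i$ is a bounded element of $\fM$ times a nonnegative integer power of
\[
\zeta=(u/\fm_+)^{1/N}\qquad\text{or}\qquad\zeta'=(\fm_-/u)^{1/N}.
\]
We put $\zeta=0$ if there is no $\fm_+$. Since $\zeta\zeta'\in\cS^\circ(\C)$, regrouping the power series of $\Phi$ gives $U=\Psi(\zeta)+\zeta'\Psi'(\zeta')$ with $\Psi,\Psi'\in\cS^\circ(\cO(E))$. If $\Psi\neq0$, let $b$ be the order at $0$ of the limit of its normalization. Split $\Psi$ into its Taylor terms of degree less than $b$ and $\zeta^b$ times a remainder. Do the same for $\Psi'$. This writes $U$ as a finite sum of terms $\fm_iV_i$ with $\lim V_i\neq0$, where the monomials $\fm_i$ contain distinct powers of $u$. Factoring out the largest proves (c).

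In case (II) put $\fM'=\fM$. A {\bf disc coordinate} is a germ $\zeta=(\tau-a)/\fm$ which tends to zero, where $a\in\cS$ and $\fm\in\fM$. Of two disc coordinates, one is an affine function of the other with coefficients in $\cS^\circ(\C)$. Hence the germs $U=\Psi(\zeta)$ with $\Psi\in\cS^\circ(\cO(E))$ satisfy (a), and we let them form $\cS'^\circ(E)$.

For (c), normalize $\Psi$. Let $b$ be the order at $0$ of its limit, and $e_b$ the leading Taylor coefficient of the limit. If $b=0$ we are done. Otherwise choose a functional $\phi$ with $\phi(e_b)=1$. By the implicit function theorem there is $\rho\in\cS$, tending to zero, with $(\phi\Psi)^{(b-1)}(\rho)=0$. Apply (II) to the real part of $a+\fm\rho$ and (c) to its imaginary part. We obtain
\[
\zeta-\rho=\fm_1(c+\zeta_1),
\]
where $\fm_1\to0$, $c\in\C\setminus\{0\}$, and $\zeta_1$ is a disc coordinate.

The $b$-th Taylor coefficient of $y\mapsto\Psi(\rho+\fm_1y)$ is $\fm_1^b(e_b+o(1))$, and the higher terms are $O(\fm_1^{b+1})$ for $|y|<2|c|$. So the normalization of this function tends to a nonzero polynomial of degree at most $b$. If the degree is $b$, then its image under $\phi$ is monic without a term of degree $b-1$, and so differs from $(y-c)^b$. In either case the order at $c$ is less than $b$. We pass to the coordinate $\zeta_1$ and conclude by induction on $b$.

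In all three cases we put $x=\Re\tau$. Along the new filter we then have $\log\fm=o(x)$ for every $\fm\in\fM'$.

\begin{step}
We adjoin the exponentials.
\end{step}

We keep the filter and put $\fM''=\fM'\cdot e^{\R\tau}$. A germ $U$ belongs to $\cS''^\circ(E)$ if there are the following data: a cell $D$, a set $I\subseteq(0,\infty)$ whose bounded subsets are finite, coefficients $p_0\in\cS'^\circ(E)$ and $p_\alpha\in\cS'(E)$ for $\alpha\in I$, and constants $0<\theta<1$ and $\delta>0$. We require that $U$ and all coefficients be holomorphic on $D$, and that on $D$, with $N=e^{\delta x}$,
\begin{equation}\label{eq:gevrey}
\sum_{0<\alpha\leq N}\|p_\alpha\|e^{-\theta\alpha x}\leq1,\qquad\Big\|U-\sum_{0\leq\alpha\leq N}p_\alpha e^{-\alpha\tau}\Big\|\leq e^{-N}.
\end{equation}
We may always shrink $D$. Increasing $\theta$ makes the first sum exponentially small in $x$. Decreasing $\delta$ improves the second bound to $2e^{-(1-\theta)Nx}$, with the new $N$. This absorbs any factor $e^{Cx}$. In particular $U=p_0+O(e^{-\eps x})$ for some $\eps>0$, and pairs can be formed. Property (b) is clear.

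For (a), let $\Phi$ be holomorphic near $\lim p_0$. Its multilinear Taylor coefficients $\Phi_l(p_0)$ belong to $\cS'^\circ$ and have norm at most $C^{l+1}$ on one cell. Put
\[
q_0=\Phi(p_0),\qquad q_\alpha=\sum_{l\geq1}\ \sum_{\substack{\alpha_1,\ldots,\alpha_l\in I\\ \alpha_1+\dots+\alpha_l=\alpha}}\Phi_l(p_0)(p_{\alpha_1},\ldots,p_{\alpha_l}).
\]
Each of these sums is finite. We may assume that the first sum $\varsigma$ in \eqref{eq:gevrey} is so small that $\sum_{l\geq1}C^{l+1}\varsigma^l\leq1$. This is the first inequality for the $q_\alpha$. The same majorant shows that in $\Phi(\sum_{\alpha\leq N}p_\alpha e^{-\alpha\tau})$ the terms of total exponent greater than $N$ contribute at most $e^{-(1-\theta)Nx}$. Decreasing $\delta$ gives the second inequality.

For (c), suppose first that all $p_\alpha$ vanish as germs. Then they vanish on the connected set $D$, so $\|U\|\leq\exp(-e^{\delta x})$ on $D$. Lemma \ref{lem:quasi} below, applied after composing with functionals, gives $U=0$. Its proof uses only level $k-1$ and Step 1.

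Otherwise let $p_{\alpha_0}$ be the first nonzero coefficient and $\fm$ its leading monomial. We claim that $e^{\alpha_0\tau}U/\fm$ satisfies \eqref{eq:gevrey} with coefficients $p_{\alpha_0+\alpha}/\fm$, any $\theta'\in(\theta,1)$, and a smaller $\delta$. In the first sum, the term of index $\alpha$ is the old term of index $\alpha_0+\alpha$ multiplied by $|\fm|^{-1}e^{(\theta\alpha_0-(\theta'-\theta)\alpha)x}$. This factor is at most $\frac12$ for all $\alpha$ beyond a fixed bound. Each of the finitely many other terms tends to zero, since elements of $\cS'(E)$ are bounded by $e^{o(x)}$. In the second inequality we lose only a factor $e^{Cx}$. This proves (c).

We take $(\cS'',\fM'')$ as the structure of level $k$.

\begin{step}
We prove the assertion on Dulac functions.
\end{step}

By induction we may assume that $T+w=c\tau+T'$. Here $c>0$, the variable $w$ ranges over a disc, and $T'=o(x)$ is affine in $w,\tau_1,\ldots,\tau_{k-1}$. The coefficients $p_{cj}=e^{-jT'}\mathsf p_j(T+w)$ lie in $\cS'(\cO(E))$. For $1\leq j\leq e^{\delta x}/c$, the difference of two consecutive estimates \eqref{eq:dulac} gives $\|p_{cj}\|\leq e^{j(C\delta+o(1))x}$, uniformly in $j$. For $\theta=\frac12$ and small $\delta$ this yields the first inequality in \eqref{eq:gevrey}. The second follows from \eqref{eq:dulac} with $n=\lfloor N/c\rfloor+1$.
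\end{proof}

\subsection{Quasianalyticity}

\begin{lem}\label{lem:quasi}
Let $h$ be holomorphic on a cell $D$ of level $k\geq1$. If $|h|\leq\exp(-e^{\delta\Re\tau_k})$ on $D$ for some $\delta>0$, then $h=0$.
\end{lem}

\begin{proof}
We restrict $h$ to a suitable curve.
\setcounter{step}{0}

\begin{step}
Let $D$ be a cell of level $k$, let $h\not\equiv0$ be real analytic on its real points, and let $S$ be a finite set of monomials of level $k$. There are a constant $C$ and a real curve $\gamma\colon[s_0,\infty)\to D$ with $\tau_1(\gamma(s))=e^s$ and $h\circ\gamma\not\equiv0$ such that the following holds. Put
\[
\ell(s)=\Big(\log\tau_k+\sum_{\fm\in S}|\log\fm|\Big)(\gamma(s)).
\]
Then $\gamma$ extends holomorphically, with values in $D$, to each disc $|s'-s|<\ell(s)^{-C}$. On this disc $\log\fm\circ\gamma$ varies by at most $1$, for every $\fm\in S$.
\end{step}

We may shrink $D$, and so assume $\ell\geq2$. By the Schwarz lemma, increasing $C$ makes the variations as small as we wish.

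For $k=1$ the cell is a sector, and we take $\gamma(s)=e^s$. The monomials are $e^{\alpha\tau}\tau^q$. If one with $\alpha\neq0$ lies in $S$, then $\tau=O(\ell)$. The claim follows in this case.

Let $k>1$. In case (0) put $\mathsf a=a$. In cases (I) and (II) let $b_-<\tau<b_+$ describe the real points of \eqref{eq:cells} with $\eps/2$ in place of $\eps$. If $b_+=\infty$, replace it by $b_-+1$. The graphs of $\mathsf a=b_-+\kappa(b_+-b_-)$, for $0<\kappa<1$, sweep out an open set. We can therefore choose $\kappa$ such that $h$ does not vanish identically on the graph.

On the graph, $\tau$ and, in case (I), $u$ become positive elements of level $k-1$. The ratios in \eqref{eq:cells} have limits of modulus at most $\eps/2$. Hence over a small cell $D'$ of level $k-1$ the conditions on moduli hold on the complex graph. We may also assume that over $D'$ the normalizations of $\tau$ and $u$ are close to their positive limits.

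Write the elements of $S$ as $\fm'u^qe^{\alpha\tau}$ with $\fm'$ of level $k-1$. Let $S'$ consist of these $\fm'$ and of the leading monomials of $\tau$ and $u$ on the graph. Apply the induction hypothesis to $D'$, $S'$ and the restriction of $h$, and lift the resulting curve to the graph.

Along the lifted curve we have $0\leq\log u\leq\log\tau+C$. If some $\alpha\neq0$ occurs in $S$, we also have $\tau=O(\ell)$. Hence the function $\ell$ of level $k-1$ is $O(\ell)$. On discs of radius $\ell^{-C}$ the functions $\log\tau$, $\log u$ and $\log\fm'$ therefore vary little. In particular the conditions on arguments hold, and the discs are mapped into $D$. If some $\alpha\neq0$ occurs, we shrink the discs by a further factor $C\tau=O(\ell)$, after which $\tau$ itself varies little. This completes the induction.

\begin{step}
We prove the lemma.
\end{step}

Suppose that $h\neq0$. Apply Step 1 with $S$ consisting of the leading monomial of $\tau_k$. Choose arbitrarily large $s$ at which $\tau_k\circ\gamma$ attains its maximum over $[s_0,s]$, and put $L=\log\tau_k(\gamma(s))\geq s$. The function $h\circ\gamma$ is holomorphic and bounded by $1$ on the $L^{-C}$-neighbourhood of $[s_0,s]$. On the disc about $s$ we have $\log|h\circ\gamma|\leq-\exp(\delta e^L/C)$.

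We apply the three circles theorem along a chain of $O(L^{C+1})$ discs. At any fixed $s_1\geq s_0$ this gives
\[
\log|h(\gamma(s_1))|\leq-2^{-O(L^{C+1})}\exp(\delta e^L/C).
\]
The right-hand side tends to $-\infty$. Thus $h\circ\gamma\equiv0$, a contradiction.
\end{proof}

\subsection{Solving equations}
From now on $\cS$ is a structure of level $k\geq1$ as constructed above.

\begin{lem}\label{lem:transfer}
Let $h_0,\ldots,h_l\in\cS(\cO(\C))$ be functions of $y\in\C^b$. Suppose that there are $y_n\to0$ which solve
\[
h_1=\dots=h_l=0,\qquad h_0\neq0
\]
at $t_n$ for most $n$. Then this system has a solution $y\in\cS^b$ which tends to zero.
\end{lem}

\begin{proof}
We use induction on $b$, the case $b=0$ being clear. Discard the $h_i$ which are zero and normalize the others. After a linear change of $y$, all their limits are regular in $y_b$. The contour integrals in the Weierstrass preparation theorem depend holomorphically on the function which is prepared. By (a) we may therefore replace each $h_i$ by a monic polynomial in $y_b$ which has the same zeros on a fixed polydisc. Its coefficients are elements of $\cS^\circ(\cO(\C))$ in the variable $y'=(y_1,\ldots,y_{b-1})$. Its limit at $y'=0$ is a power of $y_b$.

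If no equation remains, take $y'=0$ and let $y_b$ be a small monomial which is not a root of $h_0$. Otherwise we use Chevalley's theorem. Solvability of the system in $y_b$ is a finite disjunction of systems of the same form in the coefficients, and this description is valid over both algebraically closed fields $\C$ and $\cS$. One of these systems is satisfied by $y_n'$ for most $n$. By induction it has a solution $y'$ over $\cS$ which tends to zero. We obtain $y_b\in\cS$, and $y_b\to0$ because it is a root of $h_1(y',\cdot)$.
\end{proof}

\subsection{A slow direction}
The next lemma produces the iterated logarithms.

\begin{lem}\label{lem:vector}
Let $U\in\cS^\circ(E)$, and let $\fm$ be a monomial with $\ell\coloneqq\log\fm(t_n)\to\infty$. There are tangent vectors $Y$ at the points $t_n$ such that, with $r=k$,
\begin{itemize}
\item[(i)] $Y\log\fm=1$;
\item[(ii)] $Y\log\fn=O(1)$ for every monomial $\fn$ with $\log\fn=O(\ell)$;
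\item[(iii)] $Y\log\fn=O\big(|\log\fn|^2/\omega_r(\ell)\big)$ for every monomial $\fn$;
\item[(iv)] $YU=O\big(1/\omega_r(\ell)\big)$.
\end{itemize}
\end{lem}

\begin{proof}
We follow the construction in Proposition \ref{prop:tower}. At level zero there is no such $\fm$. The assertions become weaker as $r$ increases, and they do not change if $\ell$ is replaced by a comparable sequence.
\setcounter{step}{0}

\begin{step}
The lemma holds for $\cS'$ with $r=k-1$.
\end{step}

There is nothing to do in case (0). In case (II) write $U=\Psi(\zeta)$. Apply the induction hypothesis to $\Psi$, and lift $Y$ such that $Y\zeta=0$.

In case (I) write $U=\Phi(v,\xi_1,\ldots,\xi_l)$. Since $\xi_i|\log\xi_i|^2\to0$, assertion (iv) follows from (iii) and the bound (iv) for $v$. The logarithms of monomials span a finite-dimensional real vector space, so they have only finitely many orders of magnitude. Choose $\mathfrak v\in u\fM$ with $|\log\mathfrak v|$ of least order. Write $\fn=\mathfrak v^q\fn_0$ with $\fn_0\in\fM$. If $q\neq0$, then $\log\mathfrak v=O(\log\fn)$. In every case $\log\fn_0=O(\log\fn)$.

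Now write $\fm=\mathfrak v^q\fm_0$. If $|\log\fm_0|\asymp\ell$, we apply the induction hypothesis to $v$ and $\fm_0^{\pm1}$, adjust the sign, and lift $Y$ such that $Y\mathfrak v=0$. Then $Y\log\fn=Y\log\fn_0$, and (i)--(iii) follow.

Otherwise $q\neq0$ and $|\log\mathfrak v|\asymp\ell$. We let $Y$ be the multiple of $\partial/\partial\tau$ with $Y\log u=1/q$. Then $Yv=0$. Each $Y\log\fn$ is a constant, which vanishes unless $\ell=O(\log\fn)$. Hence (i)--(iii) hold even with $r=0$.

\begin{step}
Every cell of level $k$ contains a ball about $t_n$ of radius $e^{-o(\tau_k)}$ on which $\tau_1,\ldots,\tau_k$ vary by at most $1$.
\end{step}

This is clear for $k=1$. Let $k>1$. On such a ball of level $k-1$, the finitely many elements of level $k-1$ which define the cell are bounded by $e^{O(\tau_{k-1})}$. By Cauchy's estimates their derivatives are bounded by $e^{o(\tau_k)}$ on the ball of half the radius. The defining inequalities hold at $t_n$ with margins at least $e^{-o(\tau_k)}$. The claim follows.

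\begin{step}
The lemma holds for $\cS''$ with $r=k$.
\end{step}

Write $U=p_0+O(e^{-\eps x})$ as in \eqref{eq:gevrey}. Let $U'$ be the tuple which consists of $p_0$ and the normalizations of $\tau_1,\ldots,\tau_k$ in $\cS'$.

If $\fm\in\fM'$, apply Step 1 to $\fm$ and $U'$. Then $Y\tau=O(\tau\log^2\tau/\omega_{k-1}(\ell))$. Monomials outside $\fM'$ satisfy $|\log\fn|\asymp\tau$, while $\ell=o(\tau)$. So (iii) holds for them, and (ii) does not concern them.

If $\fm=e^{\alpha\tau}\fm'$ with $\alpha>0$ and $\fm'\in\fM'$, then $\ell\asymp\tau$. Apply Step 1 to $U'$ and the leading monomial of $\tau$, and call the resulting vectors $Y'$. By (i), (ii) and (iv),
\[
Y'\tau=(1+o(1))\tau,\qquad Y'\tau_j=O(\tau_j),\qquad Y'\log u_j=O(1).
\]
Hence $Y'\log\fn=o(\tau)$ for all $\fn\in\fM'$, and $Y'\log\fm=(\alpha+o(1))\tau$. Put $Y=Y'/(Y'\log\fm)$. Since $\tau\,\omega_{k-1}(\log\tau)=\omega_k(\tau)\leq\tau^2$, assertions (i)--(iii) hold with $r=k$.

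In both cases (iv) holds for $p_0$, and $|Y|=O(\tau^2)$ by (iii). By Step 2 and Cauchy's estimate, $Y(U-p_0)=O(e^{-\eps\tau/2})$. As $\ell=O(\tau)$, this proves (iv) for $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gradient}]
Assume by contradiction that there are real points $(z_n,T_n)$, with $z_n\to0$ and all $T_{j,n}\to\infty$, at which
\[
|f-f_\infty|=e^{-L_n},\qquad|\nabla f|=o\big(e^{-L_n}\omega_{m+2}(L_n)\big).
\]
Then $L_n\to\infty$. Choose $M_n\to\infty$ such that
\begin{equation}\label{eq:contra}
|\nabla f|(z_n,T_n)\leq e^{M_n-L_n},\qquad e^{M_n}=o\big(\omega_{m+2}(L_n)\big).
\end{equation}
Split off from $(T_n,L_n,M_n)\in\R^{m+2}$ its component along its limiting direction, and repeat this with the orthogonal remainder as long as that is unbounded. We obtain
\[
(T_n,L_n,M_n)=\sum_{i=1}^k\tau_{i,n}c_i+w_n,\qquad1\leq k\leq m+2,
\]
with fixed vectors $c_i$, bounded $w_n$, and $\tau_{i,n}$ as in Proposition \ref{prop:tower}. Let $\cS$ be the resulting structure. After changing $w_n$ by a bounded sequence we have $\tau_{i,n}=\tau_i(t_n)$.

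We substitute $(T,L,M)=\sum\tau_ic_i+w$ and consider the equations
\begin{equation}\label{eq:finalsystem}
f-f_\infty=b_0e^{-L},\qquad\partial_zf=b\,e^{M-L},\qquad e^{T_j/8}\partial_{T_j}f=b_je^{M-L}
\end{equation}
for the unknown $y=(z,w,b_0,b,b_1,\ldots,b_m)$. At the points $t_n$ they have bounded solutions $y_n$ with $|b_{0,n}|=1$. By Proposition \ref{prop:tower} and property (a), both sides of each equation are elements of $\cS(\cO(\C))$ in the variable $y-\lim y_n$. Lemma \ref{lem:transfer} gives a solution $y$ over $\cS$ with $\lim y=\lim y_n$. Thus \eqref{eq:finalsystem} becomes a system of identities between holomorphic functions on a cell. The values of $L$ and $M$ at $t_n$ are $L_n+o(1)$ and $M_n+o(1)$.

Apply Lemma \ref{lem:vector} to the leading monomial of $e^L$ and to the tuple $U=(y,e^{-T_1/8},\ldots,e^{-T_m/8})$. Differentiate the first identity in \eqref{eq:finalsystem} along $Y$, insert the others, and divide by $e^{-L}$. We obtain
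\[
Yb_0-b_0\,YL=e^M\Big(b\cdot Yz-8\sum_{j=1}^mb_j\,Y\big(e^{-T_j/8}\big)\Big).
\]
The left-hand side has modulus $1+o(1)$. The right-hand side is $O(e^{M_n}/\omega_k(L_n))$. Since $k\leq m+2$, it tends to zero by \eqref{eq:contra}. This contradiction proves the theorem.
\end{proof}

\end{document}
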